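\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\parskip=\medskipamount

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lie}{{\cal L}}
\newcommand{\Sp}{{\cal S}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\title{Routhian systems of contact type below the Ma\~n\'e critical value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study the energy levels of exact magnetic systems, which are the Routhian reductions of geodesic flows by a cyclic coordinate. The contact type conjecture asserts that, except on the two-torus, no level below the Ma\~n\'e critical value is of contact type. We show that the conjecture is false on every closed manifold of dimension at least three. In dimension at least four, the levels that are not of contact type can be prescribed to be any non-empty finite set. In particular, every level except the critical one can be of restricted contact type. In dimension three the same holds up to arbitrarily short intervals of energies. The magnetic field can be confined to an arbitrary ball, and the failure of the conjecture persists under perturbation.
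\end{abstract}

\section{Introduction and outline}

Routhian reduction replaces a Lagrangian system with symmetry by a smaller one, at the price of a gyroscopic term. Langerock, Cantrijn and Vankerschaver~\cite{LCV} identified this procedure with Marsden-Weinstein reduction, and thereby described the symplectic geometry that survives when the momentum is fixed. The next step in the study of a reduced system is to fix the energy as well, and one would like to know which geometry survives this second step. The basic case is the Routhian of a geodesic flow with one cyclic coordinate. Up to a constant it has the form
\begin{equation}\label{eq:L}
L(v)=\tfrac12 g(v,v)+\theta(v),
\end{equation}
with $g$ a Riemannian metric and $\theta$ a 1-form on a closed manifold $M$. It describes a charged particle in the magnetic field $d\theta$. The question is whether the energy level $\Sigma_k=\{\frac12g(v,v)=k\}$ is of \emph{contact type}, so that the reduced motion is a reparametrized Reeb flow.

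The known answers involve the Ma\~n\'e critical values $c_u\le c_0$, whose definition is recalled in section~\ref{sec:prelim}. For $k>c_0$ one can add a total time derivative to $L$ so that Jacobi's principle defines a Finsler metric, and $\Sigma_k$ is of contact type~\cite{CIPP}. If $M$ is not the two-torus, the levels between $c_u$ and $c_0$ are not of contact type~\cite{Con}. The \emph{contact type conjecture} states that, if $M$ is not the two-torus, no level with $0<k<c_u$ is of contact type either (see~\cite{Abb,DMS}, and~\cite{CFP} for the role of the critical values in symplectic topology). It would make $c_0$ the exact threshold for a reduced system to be a Reeb flow. It holds for surfaces~\cite{CMP}, and Deschamps, Maier and Stalljohann~\cite{DMS} verified it for an infinite-dimensional class of systems on manifolds of arbitrary dimension.

The main result of this paper, Theorem~\ref{thm:main}, disproves the conjecture on every closed manifold of dimension at least three. If $\dim M\ge4$, we construct a system with $c_u=c_0>0$ for which \emph{every} level except the critical one is of restricted contact type. More generally, the exceptional levels can be any non-empty finite set. If $\dim M=3$ we obtain slightly less: the exceptional levels are confined to arbitrarily short prescribed intervals. In all cases the counterexamples to the conjecture contain an open set of Lagrangians, and hence real analytic ones.

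\paragraph{A charged particle with two cyclic coordinates.}
The mechanism can be seen in an example that is solved by the classical procedure of Routh. For comparison, we first state what happens in dimension two.

\begin{theorem}[Surfaces~\cite{CMP}]\label{thm:surf}
Let $M$ be a closed oriented surface other than the torus. Then $\Sigma_k$ is of contact type if and only if $k>c_0$.
\end{theorem}

The obstruction comes from periodic orbits of negative total action $\int(L+k)\,dt$, which on a surface exist at all energies below $c_0$ by the method of Taimanov~\cite{Tai}. Now consider, on $\R^3$,
\begin{equation}\label{eq:sol}
L=\tfrac12\left(e^{2z}\dot x^2+e^{-2z}\dot y^2+\dot z^2\right)+e^z\dot x .
\end{equation}
The coordinates $x$ and $y$ are cyclic. If their momenta are $\mu_1$ and $\mu_2$, the Routhian is
\[
R^\mu=\tfrac12\dot z^2-\tfrac12(\mu_1e^{-z}-1)^2-\tfrac12\mu_2^2e^{2z}.
\]
The reduced equation reads $\ddot z=\mu_1e^{-z}(\mu_1e^{-z}-1)-\mu_2^2e^{2z}$. Along a solution of energy $k$ we therefore have
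\begin{equation}\label{eq:squares}
L+k=\ddot z+\dot z^2+2\mu_2^2e^{2z}.
\end{equation}
The action density is a sum of squares up to a total time derivative, at every energy.

This system has a compact quotient. Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and choose linear coordinates $(x,y)$ on $\R^2$ in which $A(x,y)=(\lambda^{-1}x,\lambda y)$ with $\lambda>1$. Let $M_A$ be the quotient of $(\R^2/\Z^2)\times\R$ by the map $(q,z)\mapsto(Aq,z+\log\lambda)$. The forms $dz$, $e^zdx$ and $e^{-z}dy$ descend to $M_A$, and so does $L$. The proof of the next theorem is postponed to section~\ref{ssec:sol}.

\begin{theorem}[Two cyclic coordinates]\label{thm:sol}
For the Lagrangian~\eqref{eq:sol} on $M_A$ we have $c_u=c_0=\frac12$. The level $\Sigma_k$ is of restricted contact type for all $k>0$ with $k\ne\frac12$, and $\Sigma_{1/2}$ is not of contact type.
\end{theorem}

In geometric terms, the identity~\eqref{eq:squares} is caused by the vector field $\partial_z$. This is not a symmetry of $L$. Its flow multiplies the magnetic potential by $e^t$, and it stretches lengths by at most the same factor. We show that such a \emph{scaling symmetry} makes the subcritical levels contact, and that it can be built inside a ball of any manifold of dimension at least three.

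Several ingredients have appeared before. Magnetic flows on $M_A$ were studied by Butler and Paternain~\cite{BP}, and the Hamiltonian of~\eqref{eq:sol} was used by Macarini and Schlenk~\cite{MS} as an example concerning topological entropy. As far as we know, its contact property has not been observed. The use of hyperbolic flows to produce Liouville forms goes back to McDuff, Geiges and Mitsumatsu~\cite{McD,Gei,Mit}, and Huang~\cite{Hua} used attractors for that purpose. Here we need in addition that the boundary is an energy level of a Lagrangian of the form~\eqref{eq:L} on a prescribed manifold.

\paragraph{Plan of the paper.}
Section~\ref{sec:prelim} fixes the notation and recalls the definitions. In section~\ref{sec:scaling} we introduce scaling symmetries and determine which of the corresponding energy levels are of contact type. In section~\ref{sec:any} we construct scaling symmetries on an arbitrary manifold and prove the main theorem. Section~\ref{sec:exam} returns to Routhian reduction and explains why surfaces behave differently.

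\section{Routhian systems and their energy levels}\label{sec:prelim}

The material in this section is standard; see~\cite{LCV} for the symplectic description of Routhian systems and~\cite{Abb} for the critical values.

\subsection{The symplectic structure}

\paragraph{Notations.}
Throughout, $M$ is a closed connected manifold of dimension $n$, and $\tau_M:TM\to M$ is the projection. All objects are smooth unless stated otherwise. Norms of vectors and covectors are taken with respect to $g$, the Levi-Civita connection is $\nabla$, and $\theta^\sharp$ is the vector field dual to $\theta$. The square of a 1-form is its symmetric square. The flow of a vector field $Y$ is denoted by $\phi_t$.

For the Lagrangian~\eqref{eq:L}, the Legendre transformation is $\F L(v)=g(v,\cdot)+\theta$. The Poincar\'e-Cartan 1-form on $TM$ is $\Theta_L(w)=\langle\F L(v),T\tau_M(w)\rangle$ for $w\in T_v(TM)$. The symplectic form is $\Omega_L=d\Theta_L$ and the energy is $E=\frac12|v|^2$. The Euler-Lagrange vector field $X$ satisfies $i_X\Omega_L=-dE$, and its integral curves are the velocities $v(t)$ of the solutions of
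\begin{equation}\label{eq:motion}
g(\nabla_tv,w)=d\theta(w,v)\qquad\text{for all }w.
\end{equation}
We write
\begin{equation}\label{eq:a}
a:=\Theta_L(X)=|v|^2+\theta(v)=L+E
\end{equation}
for the action density.

\paragraph{Contact type.}
\begin{definition}
Let $k>0$. The level $\Sigma_k=E^{-1}(k)$ is of contact type if the restriction of $\Omega_L$ to $\Sigma_k$ has a primitive $\alpha$ such that $\alpha(X)$ vanishes nowhere. It is of restricted contact type if $\alpha$ can be taken to be the restriction of a primitive of $\Omega_L$ on $TM$.
\end{definition}
In that case $\alpha$ is a contact form with Reeb vector field $X/\alpha(X)$. By~\eqref{eq:a}, the form $\Theta_L$ itself shows that $\Sigma_k$ is of restricted contact type when $\sqrt{2k}>\max|\theta|$.

\subsection{The critical values}

For a closed piecewise $C^1$ curve $\Gamma$ of length $\ell(\Gamma)$, put
\[
A_k(\Gamma)=\sqrt{2k}\,\ell(\Gamma)+\int_\Gamma\theta .
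\]
This is the infimum of $\int(L+k)\,dt$ over all reparametrizations of $\Gamma$, with free period.

\begin{definition}
The critical value $c_u$ is the infimum of those $k>0$ for which $A_k\ge0$ on all contractible closed curves. The strict critical value $c_0$ is defined in the same way, using the null-homologous closed curves.
\end{definition}

These definitions make sense for continuous metrics. They give at once
\begin{equation}\label{eq:upper}
c_u\le c_0\le\tfrac12\max|\theta|^2 .
\end{equation}
If $g$ is replaced by a metric between $C^{-1}g$ and $Cg$, each critical value changes by at most a factor $C$. Hence $c_u$ and $c_0$ depend continuously on $g$ in the $C^0$ topology.

\section{Scaling symmetries}\label{sec:scaling}

\subsection{The momentum of a scaling symmetry}

We allow metrics of class $C^1$ in the following definition. This will be needed in dimension three, where the metric is smoothed at the very end.

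\begin{definition}\label{def:scaling}
A scaling system on a compact manifold, possibly with boundary, is a triple $(g,\theta,Y)$ consisting of a $C^1$ Riemannian metric, a smooth 1-form and a smooth vector field, such that
\begin{enumerate}
\item[(S1)] $i_Yd\theta=\theta$;
\item[(S2)] the symmetric tensor $P=g-\frac12\Lie_Yg$ is positive semi-definite;
\item[(S3)] $g(Y,u)=0$ whenever $P(u,u)=0$.
\end{enumerate}
Its set of critical speeds is $\Sp=\{\,|\theta(u)|\;:\;|u|=1,\ P(u,u)=0\,\}$.
\end{definition}

Condition (S1) is equivalent to $\theta(Y)=0$ together with $\Lie_Y\theta=\theta$. It does not involve the metric. The momentum associated with $Y$ is the function
\[
J(v)=\langle\F L(v),Y\rangle=g(Y,v)
\]
on $TM$. It is not conserved, but its derivative is the action density up to the quadratic form $P$.

\begin{lemma}\label{lem:virial}
Let $g$ be any smooth metric on $M$, and let $\theta$ and $Y$ satisfy (S1). Then
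\begin{equation}\label{eq:virial}
X(J)=a-P(v,v).
\end{equation}
For $\kappa\in\R$, consider the primitive
\[
\alpha_\kappa=\Theta_L-dJ+\kappa\,d(aJ)
\]
of $\Omega_L$. At a vector $v=ru$ with $|u|=1$ and $r>0$ we have
\begin{equation}\label{eq:alpha}
\alpha_\kappa(X)=r^2\big(P(u,u)+\kappa\,G(u,r)\big),
\end{equation}
where
\[
G(u,r)=\big(r+\theta(u)\big)\big(r+\theta(u)-rP(u,u)\big)
+g(Y,u)\big(r(\nabla_u\theta)(u)+d\theta(\theta^\sharp,u)\big).
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:motion} and (S1),
\[
X(J)=g(\nabla_vY,v)+d\theta(Y,v)=\tfrac12(\Lie_Yg)(v,v)+\theta(v)=a-P(v,v).
\]
Consequently
\[
\alpha_\kappa(X)=P(v,v)+\kappa\Big(a\big(a-P(v,v)\big)+J\,X(a)\Big).
\]
Since $|v|^2$ is conserved, \eqref{eq:motion} gives $X(a)=(\nabla_v\theta)(v)+d\theta(\theta^\sharp,v)$. Substituting $v=ru$ and $a=r(r+\theta(u))$ yields~\eqref{eq:alpha}.
\end{proof}

Note that $P$ and $G$ involve only first derivatives of the metric, and that $G$ is polynomial in $r$. They are therefore defined and continuous for a $C^1$ metric and for all $r\ge0$.

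\subsection{Levels of contact type}

\begin{theorem}\label{thm:crit}
Let $(g,\theta,Y)$ be a scaling system on $M$, and let $I\subset[0,\infty)$ be a compact set disjoint from $\Sp$. There exist $\kappa>0$ and a $C^1$ neighbourhood of $g$ with the following property. For every smooth metric in this neighbourhood, the corresponding form $\alpha_\kappa$ satisfies $\alpha_\kappa(X)>0$ on $\Sigma_{r^2/2}$ for all non-zero $r\in I$. In particular these levels are of restricted contact type.
\end{theorem}
\begin{proof}
Consider $P$ and $G$, formed with the metric $g$, as continuous functions on the compact set $\{|u|=1\}\times I$. If $P(u,u)=0$, then (S3) gives
\[
G(u,r)=\big(r+\theta(u)\big)^2 .
\]
This is positive, because $|\theta(u)|\in\Sp$ and $r\notin\Sp$. By (S2), the function $P$ is thus bounded below by a positive constant on the compact subset where $G\le0$. For small $\kappa>0$ we get $P+\kappa G>0$ on that subset. Elsewhere the inequality holds because $P\ge0$ and $G>0$.

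We fix such a $\kappa$. The strict inequality $P+\kappa G>0$ on a compact set involves only the 1-jet of the metric, so it persists for all metrics that are $C^1$-close to $g$. These metrics need not satisfy (S2) or (S3), but Lemma~\ref{lem:virial} only requires (S1). The theorem now follows from~\eqref{eq:alpha}.
\end{proof}

\subsection{The critical levels}

We still have to show that the levels just found lie below $c_u$. The curves of negative action are produced by the flow of $Y$.

\begin{definition}
Let $\rho>0$. A $C^1$ arc $\gamma:[0,1]\to M$ is $\rho$-expanding if its images $\gamma_T=\phi_T\circ\gamma$ satisfy $\theta(\dot\gamma_T)=\rho|\dot\gamma_T|>0$ for all $T\ge0$.
\end{definition}

\begin{lemma}\label{lem:critical}
Let $(g,\theta,Y)$ be a scaling system on $M$ with a $\rho$-expanding arc $\gamma$. Then,
\begin{enumerate}
\item $c_u\ge\rho^2/2$;
\item if $g$ is smooth, $n\ge3$, and $|\theta|\le\rho$ on an open set containing all arcs $\gamma_T$ with $T\ge0$, the level $\Sigma_{\rho^2/2}$ is not of contact type.
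\end{enumerate}
\end{lemma}
\begin{proof}
1. From $\phi_T^*\theta=e^T\theta$ we obtain
\[
\rho\,\ell(\gamma_T)=\int_{\gamma_T}\theta=e^T\rho\,\ell(\gamma).
\]
Let $\Gamma_T$ be the boundary of the rectangle $(s,t)\mapsto\phi_t(\gamma(s))$, with $0\le s\le1$ and $0\le t\le T$, oriented so that it runs through $\gamma_T$ backwards. This curve is contractible. Its other three sides have total length at most $\ell(\gamma)+2T\max|Y|$. Hence
\[
A_k(\Gamma_T)=\big(\sqrt{2k}-\rho\big)e^T\ell(\gamma)+O(1+T).
\]
If $k<\rho^2/2$, this is negative for large $T$.

2. Traverse $\gamma_T$ backwards with constant speed $\rho$, and let $v(t)$ be the velocity. Then $\theta(v)=-\rho^2$. As $|\theta|\le\rho$, we have equality in the Cauchy-Schwarz inequality, so that $v=-\theta^\sharp$ and $|\theta|=\rho$ along the arc. The function
\[
L+\tfrac12\rho^2=\tfrac12|v+\theta^\sharp|^2+\tfrac12\big(\rho^2-|\theta|^2\big)
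\]
is non-negative near $v(t)$ and vanishes at $v(t)$. Thus $dL=0$ along this curve, and the Euler-Lagrange equations hold. We have found an orbit segment of $X$ in $\Sigma=\Sigma_{\rho^2/2}$, of duration $e^T\ell(\gamma)/\rho$, on which $\Theta_L(X)=0$.

Suppose that $\alpha$ is a primitive of $\Omega_L$ on $\Sigma$ with $\alpha(X)$ nowhere zero. Since $\Sigma$ is compact and connected, the integral of $\alpha$ over the orbit segment has absolute value at least a positive constant times $e^T$.

On the other hand, $\alpha-\Theta_L$ is closed on $\Sigma$. The fibres of $\Sigma\to M$ are simply connected because $n\ge3$. Therefore $\alpha-\Theta_L=\tau_M^*\beta+dS$, for a closed 1-form $\beta$ on $M$ and a function $S$ on $\Sigma$. Since $\int_{\Gamma_T}\beta=0$, we have $\int_{\gamma_T}\beta=O(1+T)$. The integral of $\alpha$ over the orbit segment is thus $O(1+T)$, which is a contradiction for large $T$.
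\end{proof}

\section{Scaling systems on an arbitrary manifold}\label{sec:any}

We now place a scaling system inside a ball. This is done in two steps. We first find a compact domain in $\R^n$ that carries a scaling system whose flow enters through the boundary. We then let the system die out in a collar of this domain.

\subsection{Cores}

\begin{definition}
A core is a compact manifold $N$ with a scaling system $(g,\theta,Y)$ such that $Y$ points strictly inwards along $\partial N$, $|\theta|\le1$, $\Sp\subset\{1\}$, and there exists a $1$-expanding arc. The boundary may be empty. The core is called smooth if $g$ is smooth.
\end{definition}

\begin{lemma}\label{lem:coframe}
Let $N$ be a compact 3-manifold, and let $Y$ be a smooth vector field pointing strictly inwards along $\partial N$. Let $(\eta,\theta,\sigma)$ be a coframe, with $\eta,\theta$ smooth and $\sigma$ of class $C^1$, such that
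\[
\eta(Y)=1,\quad\theta(Y)=\sigma(Y)=0,\qquad
\Lie_Y\eta=0,\quad\Lie_Y\theta=\theta,\quad\Lie_Y\sigma=c\,\sigma,
\]
for a function $c<1$. Then $N$ is a core for the metric $g=\eta^2+\theta^2+\sigma^2$.

If $\partial N=\emptyset$ and $D^m\subset\R^m$ is the closed unit ball with coordinates $w$, then $N\times D^m$ is a core for the triple $\big(g+|dw|^2,\ \theta,\ Y-\sum_iw_i\partial_{w_i}\big)$.
\end{lemma}
\begin{proof}
Condition (S1) is part of the hypothesis. We have $|\theta|=1$, $g(Y,\cdot)=\eta$ and
\[
P=\eta^2+(1-c)\,\sigma^2 .
\]
The null vectors of $P$ form the line field $\ker\eta\cap\ker\sigma$. They are orthogonal to $Y$ and satisfy $|\theta(u)|=|u|$. This gives (S2), (S3) and $\Sp=\{1\}$. The line field is invariant under the flow. A suitably oriented integral arc in the interior of $N$ is therefore $1$-expanding.

On the product, $P$ is replaced by $P+2|dw|^2$. Its null vectors are the previous ones, and the same arc, placed at $w=0$, is $1$-expanding.
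\end{proof}

\begin{lemma}\label{lem:core4}
For every $n\ge4$ there is a smooth core of dimension $n$ that embeds in $\R^n$.
\end{lemma}
\begin{proof}
We use two facts about the Brieskorn homology sphere $N=\Sigma(2,5,7)$. First, because $\frac12+\frac15+\frac17<1$, it is the quotient $\Pi\backslash\widetilde{SL}(2,\R)$ by a discrete subgroup~\cite{Mil}. Secondly, it bounds a Mazur manifold~\cite{AK}, and the double of a Mazur manifold is $S^4$~\cite{Maz}. Thus $N$ embeds in $\R^4$. A closed hypersurface of $\R^4$ has trivial normal bundle, so $N\times D^{n-3}$ embeds in $\R^n$.

Choose a basis $Y,e,f$ of $\mathfrak{sl}(2,\R)$ with $[Y,e]=-e$ and $[Y,f]=f$. These left-invariant vector fields descend to $N$. The dual coframe $(\eta,\theta,\sigma)$ satisfies the hypotheses of Lemma~\ref{lem:coframe} with $c=-1$. Hence $N\times D^{n-3}$ is a smooth core.
\end{proof}

In dimension three a closed manifold cannot be used. We start instead from the manifold $M_A$ of the introduction, turn one closed orbit of $\partial_z$ into a repelling orbit, and remove it. This is Smale's `derived from Anosov' modification~\cite{Sma}. The regularity argument at the end of the proof is an instance of the invariant section method of Hirsch and Pugh~\cite{HP}.

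\begin{lemma}\label{lem:core3}
There is a core of dimension three that embeds in $\R^3$.
\end{lemma}
\begin{proof}
\emph{The vector field.} On $M_A$ we put $\eta=dz$, $\theta=e^zdx$ and $f=e^z\partial_y$. The curve $K=\{x=y=0\}$ is a closed orbit of $\partial_z$. The functions $\xi=e^zx$ and $\zeta=e^{-z}y$ are well-defined transverse coordinates on a tube around $K$, and
\[
\partial_z\xi=\xi,\qquad\partial_z\zeta=-\zeta,\qquad f(\xi)=0,\qquad f(\zeta)=1 .
\]
Let $\chi:[0,\infty)\to[0,1]$ be smooth and non-increasing, equal to $1$ near $0$, and with support so small that
\[
b=\tfrac32\,\zeta\,\chi(\xi^2+\zeta^2)
\]
extends by zero to a smooth function on $M_A$. Note that $f(b)=\frac32(\chi+2\zeta^2\chi')\le\frac32$. We define
\[
Y=\partial_z+bf .
\]
Then $\eta(Y)=1$ and $\Lie_Y\eta=0$. Since $d\theta=dz\wedge\theta$ and $\theta(Y)=0$, we also have $\Lie_Y\theta=\theta$.

\emph{The domain.} Near $K$ we have $Y(\xi)=\xi$ and $Y(\zeta)=\frac12\zeta$. Let $N$ be the complement in $M_A$ of a sufficiently thin tube $\{\xi^2+\zeta^2<\epsilon\}$. Then $Y$ points strictly into $N$ along $\partial N$. The manifold $N$ is the bundle over the circle with fibre a once-punctured torus and monodromy $A$. This is the exterior of the figure-eight knot~\cite[Chapter~5]{BZ}, so $N$ embeds in $\R^3$.

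\emph{The third form.} We construct $\sigma$ on all of $M_A$. Put $\sigma_1=e^{-z}dy-b\,dz$, so that $(\eta,\theta,\sigma_1)$ is the coframe dual to $(Y,e^{-z}\partial_x,f)$. The form $\Lie_Y\sigma_1$ annihilates $Y$, and hence
\[
\Lie_Y\sigma_1=c\,\sigma_1+p\,\theta
\]
for smooth functions $c$ and $p$. From $[Y,f]=(1-f(b))f$ we find
\[
c=-\sigma_1([Y,f])=f(b)-1\le\tfrac12 .
\]
The form $\sigma=\sigma_1-s\,\theta$ satisfies $\Lie_Y\sigma=c\,\sigma$ precisely when $Y(s)+(1-c)s=p$. This equation is solved by
\begin{equation}\label{eq:s}
s=\int_0^\infty W_t\cdot(p\circ\phi_{-t})\,dt,\qquad
W_t=\exp\Big(-\int_0^t(1-c)\circ\phi_{-u}\,du\Big).
\end{equation}
For $0\le u\le t$ we have $W_t/W_u\le e^{-(t-u)/2}$, and in particular $W_t\le e^{-t/2}$. The integral therefore converges uniformly, and $s$ is continuous and differentiable along $Y$.

It remains to show that $s$ is of class $C^1$. The continuous coframe $(\eta,\theta,\sigma)$ transforms as
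\[
\phi_{-u}^*\eta=\eta,\qquad\phi_{-u}^*\theta=e^{-u}\theta,\qquad
\phi_{-u}^*\sigma=e^{-u}W_u^{-1}\sigma .
\]
With respect to the continuous metric $\eta^2+\theta^2+\sigma^2$, it follows that $\|T\phi_{-u}\|\le\max(1,e^{-u}W_u^{-1})$ pointwise for $u\ge0$. Thus
\[
W_t\,\|T\phi_{-u}\|\le e^{-t/2}\qquad(0\le u\le t).
\]
The differential of the integrand in~\eqref{eq:s} is
\[
W_t\,\phi_{-t}^*dp+(p\circ\phi_{-t})\int_0^tW_t\,\phi_{-u}^*dc\;du ,
\]
and by the last estimate it is $O\big((1+t)e^{-t/2}\big)$, uniformly on $M_A$. So $s$ is $C^1$, and Lemma~\ref{lem:coframe} applies to $N$.
\end{proof}

\subsection{Extending a core}

\begin{lemma}\label{lem:extend}
Let $g_M$ be a smooth metric on $M$, let $U\subset M$ be open, and let $N\subset U$ be a core of dimension $n$ with non-empty boundary. There exists a scaling system $(g,\theta,Y)$ on $M$ such that
\begin{enumerate}
\item it equals $(g_M,0,0)$ outside a compact subset of $U$;
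\item $|\theta|\le1$ and $\Sp\subset\{1\}$;
\item it has a $1$-expanding arc whose forward images all lie in $U$;
\item $g$ is smooth outside $N$, and smooth everywhere if the core is smooth.
\end{enumerate}
\end{lemma}
\begin{proof}
Denote the metric of the core by $g_N$ and its tensor $P$ by $P_N$. Forward orbits of $Y$ stay in $N$ and never return to $\partial N$. Hence $(q,\tau)\mapsto\phi_\tau(q)$ embeds $\partial N\times[0,1]$ in $N$. We extend this map to a collar $\partial N\times[-5,1]\subset U$, with negative values of $\tau$ lying outside $N$. For $\tau\ge0$, condition (S1) gives
\[
Y=\partial_\tau,\qquad\theta=e^\tau\theta_0,
\]
where $\theta_0$ is a 1-form on $\partial N$. Choose a smooth product metric $h=C\,d\tau^2+h_0$ on the collar, with $C$ constant and $h_0$ a metric on $\partial N$, so large that $h\ge g_N$ for $0\le\tau\le1$.

\emph{The region $0\le\tau\le1$.} Here we keep $\theta$ and $Y$, and we change the metric. Let $\chi(\tau)$ be smooth and non-decreasing, equal to $0$ for $\tau\le\frac13$ and to $1$ for $\tau\ge\frac23$. Put
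\[
g=\chi g_N+(1-\chi)h .
\]
Since $\Lie_Yh=0$, we obtain
\[
P=\chi P_N+(1-\chi)h+\tfrac12\chi'\,(h-g_N).
\]
This is positive definite where $\chi<1$. Where $\chi=1$ we have $\chi'=0$, so that $g=g_N$ and $P=P_N$. No new null vectors appear, and (S2), (S3) and $\Sp\subset\{1\}$ are preserved. Because $g\ge g_N$, we still have $|\theta|\le1$.

\emph{The region $-4\le\tau\le0$.} Here we take $g=h$, and we let $\theta$ and $Y$ decay. Let $\psi(\tau)$ be smooth, equal to $1$ near $0$, positive for $\tau>-3$ and zero for $\tau\le-3$, with $0\le\psi'\le\frac12$. Define
\[
Y=\psi\,\partial_\tau,\qquad\theta=\nu\,\theta_0,\qquad
\nu(\tau)=\exp\Big(-\int_\tau^0\frac{d\tau'}{\psi(\tau')}\Big)\quad\text{for }\tau>-3,
\]
and $\nu=0$ for $\tau\le-3$. Near $\tau=0$ we have $\nu=e^\tau$, so this matches the previous region.

The function $\nu$ is smooth. Indeed, for each $j$,
\[
(\nu\psi^{-j})'=(1-j\psi')\,\nu\psi^{-j-1}
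\]
is positive just to the right of $-3$, because $\psi'(-3)=0$. Hence $\nu=O(\psi^j)$ for every $j$. Every derivative of $\nu$ is the product of $\nu$, a negative power of $\psi$ and a smooth function, so it tends to $0$ as $\tau\downarrow-3$.

From $\psi\nu'=\nu$ we get $i_Yd\theta=\theta$. Moreover
\[
P=h-C\psi'\,d\tau^2\ge\tfrac12h,
\]
so there are no null vectors in this region. Finally $|\theta|\le1$, because $\nu\le1$ and the $h$-norm of $\theta_0$ is at most $1$.

\emph{The rest of $M$.} Outside $N$ and the preceding region we put $\theta=0$ and $Y=0$. Then $P=g$ for any metric, and we interpolate between $h$ and $g_M$ in $-5<\tau<-4$. On the part of $N$ outside the collar we change nothing.

The set $\phi_1(N)$ is forward invariant and disjoint from $\partial N\times[0,1)$, so the system is unchanged on it. If $\gamma$ is a $1$-expanding arc of the core, then $\phi_1\circ\gamma$ is a $1$-expanding arc of the new system.
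\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\ge3$. Let $g_M$ be a Riemannian metric on $M$, let $U\subset M$ be a non-empty open set, and let $0<k_1<\dots<k_m$, with $m\ge1$.
\begin{enumerate}
\item If $n\ge4$, there is a smooth Lagrangian~\eqref{eq:L}, with $g=g_M$ and $\theta=0$ outside $U$, for which
\[
c_u=c_0=k_m .
\]
The levels $\Sigma_{k_1},\dots,\Sigma_{k_m}$ are not of contact type, and all other levels $\Sigma_k$, $k>0$, are of restricted contact type.
\item If $n=3$ and $\delta>0$, there is a smooth Lagrangian~\eqref{eq:L}, with $g=g_M$ and $\theta=0$ outside $U$, for which
\[
k_m-\delta<c_u\le c_0<k_m+\delta .
\]
The level $\Sigma_k$ is of restricted contact type for every $k>0$ such that $|k-k_j|\ge\delta$ for all $j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\rho_j=\sqrt{2k_j}$ and choose disjoint open coordinate balls $U_1,\dots,U_m$ in $U$. By Lemma~\ref{lem:core4} or Lemma~\ref{lem:core3}, each $U_j$ contains a core of dimension $n$. We extend it by Lemma~\ref{lem:extend} and multiply the resulting 1-form by $\rho_j$. This multiplication preserves (S1)--(S3), and it multiplies the critical speeds by $\rho_j$.

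The $m$ systems equal $(g_M,0,0)$ outside compact subsets of disjoint balls. They therefore combine into one scaling system $(g,\theta,Y)$ on $M$. It satisfies $\Sp\subset\{\rho_1,\dots,\rho_m\}$ and $|\theta|\le\rho_j$ on $U_j$, and it has a $\rho_j$-expanding arc with forward images in $U_j$. Lemma~\ref{lem:critical} and~\eqref{eq:upper} give
\[
k_m\le c_u\le c_0\le k_m .
\]

1. If $n\ge4$, the metric $g$ is smooth. For $k\notin\{k_1,\dots,k_m\}$ we apply Theorem~\ref{thm:crit} with $I=\{\sqrt{2k}\}$. For $k=k_j$ we apply the second part of Lemma~\ref{lem:critical}.

2. If $n=3$, the metric $g$ is of class $C^1$ and is smooth outside a compact subset of $U$. The set
\[
I=\big\{\,r\in[0,\rho_m+1]\;:\;|\tfrac12r^2-k_j|\ge\delta\text{ for all }j\,\big\}
\]
is compact and disjoint from $\Sp$. Replace $g$ by a smooth metric that agrees with it outside $U$ and lies in the $C^1$ neighbourhood provided by Theorem~\ref{thm:crit}. Take it so close to $g$ that the critical values move by less than $\delta$ and that $\max|\theta|<\rho_m+1$. The levels with $\sqrt{2k}\in I$ are of restricted contact type by Theorem~\ref{thm:crit}. Those with $\sqrt{2k}>\rho_m+1$ are of restricted contact type by~\eqref{eq:a}.
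\end{proof}

\begin{corollary}\label{cor:open}
On every closed connected manifold of dimension at least three there exist $k>0$ and a non-empty $C^1$-open set of smooth pairs $(g,\theta)$ for which
\begin{enumerate}
\item $k<c_u$ and $\Sigma_k$ is of restricted contact type;
\item every invariant probability measure $\varpi$ on $\Sigma_k$ satisfies $\int(L+k)\,d\varpi>0$. In particular, every periodic orbit of energy $k$ has positive action.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $m=1$, $k_1=1$, and $\delta=\frac14$ if $n=3$, and take $k=\frac12$. The proof provides a function $S$ on $TM$ with $(\Theta_L+dS)(X)>0$ on $\Sigma_k$. With $S$ fixed, this inequality involves only the 1-jets of $g$ and $\theta$ on a compact set, so it is $C^1$-open. The inequality $k<c_u$ is witnessed by a single contractible curve $\Gamma$ with $A_k(\Gamma)<0$, so it is open as well. Finally, $\int X(S)\,d\varpi=0$ by invariance, and~\eqref{eq:a} gives
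\[
\int(L+k)\,d\varpi=\int(\Theta_L+dS)(X)\,d\varpi>0 .\qedhere
\]
\end{proof}

Real analytic pairs are dense for any real analytic structure on $M$, so the conjecture also fails for real analytic systems. The second statement shows that the periodic orbits of negative action behind Theorem~\ref{thm:surf} have no counterpart in higher dimensions, not even in the weak form of invariant measures.

\section{Examples}\label{sec:exam}

\subsection{Two cyclic coordinates}\label{ssec:sol}

We return to the Lagrangian~\eqref{eq:sol} on $M_A$. The vector field $Y=\partial_z$ and the coframe
\[
\eta=dz,\qquad\theta=e^zdx,\qquad\sigma=e^{-z}dy
\]
satisfy the hypotheses of Lemma~\ref{lem:coframe} with $c=-1$, and $\eta^2+\theta^2+\sigma^2$ is the metric in~\eqref{eq:sol}. Thus $M_A$ is a smooth core without boundary. The momentum is $J=\dot z$, and~\eqref{eq:virial} is the identity~\eqref{eq:squares} that we found by Routhian reduction.

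Lemma~\ref{lem:critical} and~\eqref{eq:upper} show that $c_u=c_0=\frac12$ and that $\Sigma_{1/2}$ is not of contact type. Theorem~\ref{thm:crit} applies to all other levels. This proves Theorem~\ref{thm:sol}.

The same argument, with the coframe of Lemma~\ref{lem:core4}, gives the same conclusion on every compact quotient $\Pi\backslash\widetilde{SL}(2,\R)$. On these three-manifolds the intervals in the second part of Theorem~\ref{thm:main} are thus not needed for a single exceptional level. We do not know whether they can be removed on an arbitrary three-manifold.

\subsection{Routhian reduction of a geodesic flow}

Let $\dim M\ge4$, and let $(g,\theta,Y)$ be the scaling system constructed in the proof of Theorem~\ref{thm:main} for $m=1$ and $k_1=\frac12$. On $Q=M\times S^1$ consider the kinetic energy
\[
\tfrac12g(v,v)+\tfrac12\big(\dot\varphi+\theta(v)\big)^2 .
\]
The angle $\varphi$ is cyclic, with momentum $\mu=\dot\varphi+\theta(v)$. The Routhian is
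\[
R^\mu=\tfrac12g(v,v)+\mu\,\theta(v)-\tfrac12\mu^2 .
\]
By~\cite{LCV}, the Marsden-Weinstein reduced space at $\mu$ is $TM$ with the Poincar\'e-Cartan form of $R^\mu$, and the reduced energy is $\frac12|v|^2+\frac12\mu^2$.

For $\mu\ne0$ the triple $(g,\mu\theta,Y)$ is a scaling system with $\Sp\subset\{|\mu|\}$ and $|\mu\theta|\le|\mu|$. It has a $|\mu|$-expanding arc, obtained by reversing the original arc if $\mu<0$. For $\mu=0$ the reduced system is a geodesic flow. Theorem~\ref{thm:crit} and Lemma~\ref{lem:critical} now settle the question for all values of the momentum and the energy at once: the reduced level of momentum $\mu$ and energy $H>\frac12\mu^2$ is of contact type if and only if $H\neq\mu^2$.

\subsection{Surfaces, and the necessity of a scaling symmetry}

Taking $I=[0,r_0]$ in Theorem~\ref{thm:crit}, we see that in our examples a single primitive of $\Omega_L$ serves for all low energies. We end by showing that this is only possible in the presence of a vector field satisfying (S1).

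\begin{theorem}\label{thm:nec}
Let $L$ be of the form~\eqref{eq:L}. Suppose that $\Omega_L$ has a primitive $\alpha$ on a neighbourhood of the zero section of $TM$ such that $\alpha(X)\ge0$. Then, after adding a closed 1-form to $\theta$, there is a vector field $Y$ on $M$ with $i_Yd\theta=\theta$. If $M$ is a surface, then $d\theta=0$.
\end{theorem}
\begin{proof}
Define a vector field $Z$ by $i_Z\Omega_L=\alpha$. Then $Z(E)=\alpha(X)\ge0$. Write $Z=Z^i\partial_{q^i}+\hat Z^i\partial_{v^i}$ in bundle coordinates. We have
\[
Z(E)=g_{ij}(q)\,v^i\hat Z^j(q,0)+O(|v|^2),
\]
and this can only be non-negative if $\hat Z(q,0)=0$. So $Z$ is tangent to the zero section and restricts to a vector field $Y$ on $M$.

The form $\Omega_L$ pulls back to $d\theta$ on the zero section. The pull-back $\theta'$ of $\alpha$ therefore satisfies $d\theta'=d\theta$ and $\theta'=i_Yd\theta=i_Yd\theta'$. This proves the first statement.

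It follows that $\phi_t^*d\theta=e^td\theta$. On a closed surface the integral of the density $|d\theta|$ is invariant under diffeomorphisms, so it must vanish.
\end{proof}

A flow on a closed manifold can expand a non-zero 2-form exponentially only if there is a third direction available for contraction. This is the difference between Theorem~\ref{thm:surf} and Theorem~\ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{Abb} A. Abbondandolo, Lectures on the free period Lagrangian action functional, \emph{J. Fixed Point Theory Appl.} 13 (2013), 397--430.

\bibitem{AK} S. Akbulut and R. Kirby, Mazur manifolds, \emph{Michigan Math. J.} 26 (1979), 259--284.

\bibitem{BZ} G. Burde and H. Zieschang, \emph{Knots}, de Gruyter, Berlin, 1985.

\bibitem{BP} L. T. Butler and G. P. Paternain, Magnetic flows on Sol-manifolds: dynamical and symplectic aspects, \emph{Comm. Math. Phys.} 284 (2008), 187--202.

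\bibitem{CFP} K. Cieliebak, U. Frauenfelder and G. P. Paternain, Symplectic topology of Ma\~n\'e's critical values, \emph{Geom. Topol.} 14 (2010), 1765--1870.

\bibitem{Con} G. Contreras, The Palais-Smale condition on contact type energy levels for convex Lagrangian systems, \emph{Calc. Var. Partial Differential Equations} 27 (2006), 321--395.

\bibitem{CIPP} G. Contreras, R. Iturriaga, G. P. Paternain and M. Paternain, Lagrangian graphs, minimizing measures and Ma\~n\'e's critical values, \emph{Geom. Funct. Anal.} 8 (1998), 788--809.

\bibitem{CMP} G. Contreras, L. Macarini and G. P. Paternain, Periodic orbits for exact magnetic flows on surfaces, \emph{Int. Math. Res. Not.} 2004, no.~8, 361--387.

\bibitem{DMS} L. Deschamps, L. Maier and T. Stalljohann, On the contact type conjecture for exact magnetic systems, preprint, 2025.

\bibitem{Gei} H. Geiges, Examples of symplectic 4-manifolds with disconnected boundary of contact type, \emph{Bull. London Math. Soc.} 27 (1995), 278--280.

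\bibitem{HP} M. W. Hirsch and C. C. Pugh, Stable manifolds and hyperbolic sets, in \emph{Global Analysis}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 133--163.

\bibitem{Hua} Y. Huang, A dynamical construction of Liouville domains, \emph{Proc. Amer. Math. Soc.} 148 (2020), 5323--5330.

\bibitem{LCV} B. Langerock, F. Cantrijn and J. Vankerschaver, Routhian reduction for quasi-invariant Lagrangians, \emph{J. Math. Phys.} 51 (2010), 022902; arXiv:0912.0863.

\bibitem{MS} L. Macarini and F. Schlenk, Positive topological entropy of Reeb flows on spherizations, \emph{Math. Proc. Cambridge Philos. Soc.} 151 (2011), 103--128.

\bibitem{Maz} B. Mazur, A note on some contractible 4-manifolds, \emph{Ann. of Math.} 73 (1961), 221--228.

\bibitem{McD} D. McDuff, Symplectic manifolds with contact type boundaries, \emph{Invent. Math.} 103 (1991), 651--671.

\bibitem{Mil} J. Milnor, On the 3-dimensional Brieskorn manifolds $M(p,q,r)$, in \emph{Knots, Groups, and 3-Manifolds}, Ann. of Math. Studies 84, Princeton Univ. Press, 1975, 175--225.

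\bibitem{Mit} Y. Mitsumatsu, Anosov flows and non-Stein symplectic manifolds, \emph{Ann. Inst. Fourier} 45 (1995), 1407--1421.

\bibitem{Sma} S. Smale, Differentiable dynamical systems, \emph{Bull. Amer. Math. Soc.} 73 (1967), 747--817.

\bibitem{Tai} I. A. Taimanov, Closed extremals on two-dimensional manifolds, \emph{Russian Math. Surveys} 47 (1992), no.~2, 163--211.

\end{thebibliography}

\end{document}
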